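\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\BA{\mathbb{A}}\def\BC{\mathbb{C}}\def\BQ{\mathbb{Q}}\def\BZ{\mathbb{Z}}
\def\BH{\mathbb{H}}\def\BP{\mathbb{P}}\def\Qb{\overline{\mathbb{Q}}}
\def\CD{\mathcal{D}}\def\fd{\mathfrak{d}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\trdeg}{trdeg}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Zeros of modular polynomials and the Zilber--Pink conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
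We prove the Zilber--Pink conjecture for subvarieties of $Y(1)^n$ of any dimension, with respect to the special subvarieties whose levels have a large square factor. These include all special subvarieties defined by $\mathrm{SL}_2(\BQ)$, and all those whose levels involve a fixed finite set of primes. With no restriction on the levels, we prove the conjecture for every curve over $\Qb$ that does not have two disjoint symmetric pairs of coordinates. Both results come from polynomial lower bounds on the degrees of the zeros of the modular polynomials $\Phi_N$.

{\flushleft
\textbf{Keywords:} Modular polynomials, heights, unlikely intersections.\\
\textbf{Mathematics Subject Classification:} 11G18, 11G05, 11G50.}

\section{Introduction}

For $N\geq1$, let $\Phi_N\in\BZ[X,Y]$ be the modular polynomial, whose zeros are the pairs $(j(\tau),j(N\tau))$, and let $\psi(N)$ be its degree in each variable. Write $Y(1)$ for the affine $j$-line. A subvariety $S\subset Y(1)^n$ is \emph{special} if it is an irreducible component of a set defined by equations $\Phi_N(x_i,x_k)=0$ and by setting some coordinates equal to singular moduli. The \emph{levels} of $S$ are the integers $N$ such that $\Phi_N(x_i,x_k)$ vanishes on $S$ for two non-constant coordinates $x_i,x_k$, $i\neq k$. An irreducible subvariety $V\subset Y(1)^n$ is \emph{Hodge generic} if it lies in no proper special subvariety.

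The Zilber--Pink conjecture predicts that the intersections of a Hodge generic $V$ with all special subvarieties of codimension greater than $\dim V$ are not Zariski dense in $V$. Habegger and Pila \cite{HP2}, together with Pila and Tsimerman \cite{PT}, reduced it to a lower bound on the degrees of the intersection points, polynomial in the levels.

This lower bound is a question about heights. Cohen \cite{Coh} determined the asymptotic height of $\Phi_N$, and explicit bounds are due to Breuer and Pazuki \cite{BP} and to Breuer, Gij\'on G\'omez and Pazuki \cite{BGP}. In particular
\begin{equation}\label{eq:cohen}
h(\Phi_N)\ll\psi(N)\log 2N .
\end{equation}
This controls the sum of the heights of the points at which a fixed curve meets $\Phi_N=0$. It does not prevent a few points of small degree from carrying much of that sum, and these are the points one has to exclude.

For curves, Habegger \cite{Hab} and Habegger and Pila \cite{HP1} excluded them when the coordinates have different degrees, and Daw and Orr \cite{DO} did so for curves through $(\infty,\dots,\infty)$. Papas \cite{Pap} recently proved the conjecture for all curves in $Y(1)^3$. This leaves, for curves, the systems $\Phi_N(x_1,x_2)=\Phi_M(x_3,x_4)=0$. For arbitrary $V$, the arithmetic results we know of concern points whose coordinates are singular moduli, as in Pila's proof of the Andr\'e--Oort conjecture \cite{Pil1}, or lie in finitely many fixed isogeny classes.

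Our first result makes no assumption on the dimension, the field of definition or the boundary of $V$.

\begin{thm}\label{Main1}
Let $V\subset Y(1)^n$ be a Hodge generic complex subvariety and let $\varepsilon>0$. Let $\mathcal S$ be the set of special subvarieties of codimension greater than $\dim V$ such that each of their levels $N$ is divisible by a square $m^2\geq\varepsilon N^{\varepsilon}$. Then $\bigcup_{S\in\mathcal S}V\cap S$ is not Zariski dense in $V$.
\end{thm}

Relations $\tau_k=g\tau_i$ with $g\in\mathrm{SL}_2(\BQ)$ have square levels, so the theorem covers all of them. It also covers all levels whose prime factors lie in a given finite set.

For curves we can allow every level. Let $C\subset Y(1)^n$ be a curve over $\Qb$. We call a pair of indices $\{i,k\}$ \emph{symmetric} if, for some $\sigma\in\Gal(\Qb/\BQ)$ and some $r,s\geq1$, the system
\begin{equation}\label{eq:sym}
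\Phi_r(Q_i,P_k)=\Phi_s(Q_k,P_i)=0
\end{equation}
has infinitely many solutions $(P,Q)\in C\times C^\sigma$.

\begin{thm}\label{Main2}
Let $C\subset Y(1)^n$ be a Hodge generic curve over $\Qb$ that does not have two disjoint symmetric pairs. Then only finitely many points of $C$ lie on special subvarieties of codimension at least $2$.
\end{thm}

Our contribution here is the case of two disjoint relations, the other cases being in \cite{Pap}. Symmetry is a strong condition. It forces $\deg x_i=\deg x_k$. It also forces every finite value of $x_k$ at a pole of $x_i$ to be isogenous to a conjugate of a value of $x_i$ at a pole of $x_k$.

The arithmetic input for both theorems is the following. A number is \emph{non-CM} if it is not a singular modulus.

\begin{thm}\label{Main3}
There are absolute constants $0<\delta<1$ and $N_0$ with the following property. Let $N\geq N_0$, and let $\alpha,\alpha'\in\Qb$ be non-CM with $\Phi_N(\alpha,\alpha')=0$. If $d=[\BQ(\alpha,\alpha'):\BQ]\leq N^\delta$, then there are $\sigma\in\Gal(\Qb/\BQ)$ and $r,s\leq200d$ such that
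\[
\Phi_r(\alpha^\sigma,\alpha')=\Phi_s(\alpha'^{\,\sigma},\alpha)=0 .
\]
\end{thm}

The closest earlier work is by Parent \cite{Par}. Assuming a conjecture of Brumer, he bounded by $O(p^5\log p)$ the height of the quadratic points of $X_0(p)$ that do not come from $X_0^+(p)(\BQ)$. We take from him the idea of combining the rank zero quotient of $J_0(N)$, used since Mazur and Merel, with Mumford's repulsion principle. Playing a height bound against an isogeny estimate is the strategy of Bilu, Parent and Rebolledo \cite{BPR}.

We turn the rank zero quotient into an identity between two sums of N\'eron--Tate pairings, one short and one long. The long sum has the sign to which Mumford's inequality applies. The short sum needs the opposite inequality, which we obtain from a differential equation satisfied by all the curves $\Phi_N=0$. That step is in the tradition of the $G$-function method of Bombieri and Andr\'e \cite{And1}. It uses a descent on dimension, as does the interpolation theorem of \cite{OAI} on which \cite{Pap} relies.

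We do not prove the full conjecture. Remark \ref{rem:limit} explains what is missing.

\section{Preliminary results}

Heights are absolute and logarithmic. A sum $\sum_v$ runs over the places of a number field $L$ containing the data, each with weight $[L_v:\BQ_v]/[L:\BQ]$, and $|\cdot|_v$ extends the usual absolute value on $\BQ_v$.

Let $\alpha,\alpha'\in\Qb$ satisfy $\Phi_n(\alpha,\alpha')=0$. By \cite[Theorem 1.1]{Paz},
\begin{equation}\label{eq:paz}
|h(\alpha)-h(\alpha')|\ll\log 2n .
\end{equation}
If $\alpha$ is non-CM and $d=[\BQ(\alpha,\alpha'):\BQ]$, then the isogeny estimate \cite[Th\'eor\`eme 1.4]{GR} gives
\begin{equation}\label{eq:GR}
n\ll d^2\big(h(\alpha)+\log 2d\big)^2 .
\end{equation}

In this section and the next, $N$ is a large multiple of $4$ unless stated otherwise, and implied constants are absolute. Put $X=X_0(N)$, $Y=Y_0(N)$ and $J=J_0(N)$. There are no elliptic points. If $x\in Y(\Qb)$ is represented by $\tau$, we write
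\[
j(x)=j(\tau),\qquad j_N(x)=j(N\tau),\qquad h(x)=h(j(x))+\log N .
\]
We denote by $\langle x,y\rangle$ the N\'eron--Tate pairing of $x-\infty$ and $y-\infty$, extended bilinearly to divisors. By the Manin--Drinfeld theorem it vanishes when $x$ or $y$ is a cusp.

Let $R$ be the ring of integral $2\times2$ matrices with lower left entry divisible by $N$, and $R_n$ its set of elements of determinant $n$. Put $w=\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)$, and define a correspondence on $X$ by
\[
Z_n\tau=\sum_{\gamma\in\Gamma_0(N)\backslash R_n}\gamma\tau .
\]

\begin{lemma}\label{lem:winding}
We have $\deg Z_n\leq n\prod_{p^k\|n}4(k+1)$. For every divisor $\CD$ on $X$ defined over $\BQ$, every $x\in X(\Qb)$ and every $T>0$,
\begin{equation}\label{eq:winding}
\sum_{n\geq1}\frac{e^{-2\pi n/T}}{n}\langle x,Z_n\CD\rangle=\sum_{n\geq1}\frac{e^{-2\pi nT/N}}{n}\langle x,wZ_n\CD\rangle .
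\end{equation}
\end{lemma}

\begin{proof}
A coset of determinant $n$ is determined by the cosets of $(R\otimes\BZ_p)^\times$ that it generates for $p\mid n$. If $p^k\|n$, each of these has Haar measure at least $p^{-2k}/4$ in $R\otimes\BZ_p$. The elements with determinant divisible by $p^k$ have measure at most $(k+1)p^{-k}$. This bounds the degree.

The lattice $(R,\det)$ is even, of signature $(2,2)$ and level $N$. It has index $N^2$ in its dual $R^\vee=N^{-1}wR$. Its Heegner divisors in $\BH^2$ are sums of graphs of elements of $R^\vee$. By Borcherds \cite[Theorem 4.5]{Bor} and McGraw \cite{McG}, the generating series of their classes in the rational Picard group, with one component for each element of $R^\vee/R$, is a modular form of weight $2$ for the Weil representation.

Push this series to $Y\times Y$ and apply $\mathrm{Pic}(Y\times Y)\to\mathrm{End}(J)$, which kills the constant term. The zero component $\Theta(z)=\sum_{n\geq1}Z_ne^{2\pi inz}$ is then modular of weight $2$ for $\Gamma_0(N)$. The sum of all the components is $w\Theta(z/N)$. The transformation law under $z\mapsto-1/z$ therefore reads $\Theta(-1/z)=z^2N^{-1}w\Theta(z/N)$, so that
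\begin{equation}\label{eq:fricke}
\Theta\big(i/(Ny)\big)=-Ny^2\,w\,\Theta(iy).
\end{equation}

The space $J(\BQ)\otimes\BC$ is spanned by common eigenvectors $a$ of the Hecke operators $Z_p$, $p\nmid N$. The eigenvalues of $a$ are those of a newform $f$, and $L(f,1)=0$ by the theorem of Kolyvagin and Logachev (see \cite[Corollary 14.3]{Kat}). Since $Z_nZ_p=Z_{np}+pZ_{n/p}$, the modular form $\langle x,\Theta(z)a\rangle$ has the same eigenvalues. It is thus a combination of forms $f(mz)$, and its integral along the imaginary axis vanishes. Hence $\int_0^\infty\langle x,\Theta(iy)\CD\rangle\,dy=0$. Cut the integral at $y=1/T$ and apply (\ref{eq:fricke}) to the lower part.
\end{proof}

We now decompose the pairing. For a place $v$ and $x\neq\infty$, let $g_v(x,\cdot)$ be the function that is harmonic outside $\{x,\infty\}$, differs near $x$ by a bounded function from $\log|z|_v$ for a local parameter $z$, and satisfies $g_v(x,y)+\log|q(y)|_v\to0$ as $y\to\infty$. At finite places we work on the Berkovich curve, where the maximum principle holds and a harmonic function on an open disc is constant \cite{Thu}. The function $g_v$ is symmetric: it is the logarithm of the canonical distance of \cite[\S2.1]{Rum}. N\'eron's formula \cite[\S\S4--5]{Gro} gives
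\begin{equation}\label{eq:neron}
\langle x,y\rangle=\sum_vg_v(x,y)\quad(x\neq y),\qquad
\langle x,x\rangle=\sum_v\lim_{y\to x}\big(g_v(x,y)-\log|z(y)|_v\big),
\end{equation}
where $z$ is an algebraic local parameter at $x$. If the $q$-expansion of a rational function $F$ has leading coefficient $1$, then
\begin{equation}\label{eq:factor}
\log|F(y)|_v=\sum_{x\neq\infty}\mathrm{ord}_x(F)\,g_v(x,y).
\end{equation}

Let $q_c$ be the standard parameter at a cusp $c$, so $q_\infty=q$. For finite $v$, the locus $|j|_v>1$ is the disjoint union of the Tate discs $\Omega_c=\{|q_c|_v<1\}$. We put $\beta_v=-\log|q|_v$ on $\Omega_\infty$. For infinite $v$, the disc $\Omega_\infty=\{\Im\tau>1/N\}/\BZ\cup\{\infty\}$ embeds in $X$, and we put $\beta_v=2\pi(\Im\tau-1/N)$ on it. In both cases $\beta_v=0$ outside $\Omega_\infty$. We have $N\beta_v\leq\log^+|j_N|_v$, up to $O(1)$ at the infinite places, so (\ref{eq:paz}) gives
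\begin{equation}\label{eq:beta}
\sum_v\beta_v(x)\ll h(x)/N .
\end{equation}
For infinite $v$, let $\rho$ be the hyperbolic distance on $Y$. Put $\iota_v(x)=-\frac1{2\pi}\log|q_c(x)|$ if $x$ lies in one of the disjoint discs $|q_c|<e^{-2\pi}$, and $\iota_v(x)=1$ otherwise.

\begin{lemma}\label{lem:green}
We have $g_v(x,y)\leq\beta_v(x)+\beta_v(y)+\epsilon_v$, where $\epsilon_v=0$ for finite $v$ and $\epsilon_v\ll(\log N)/N$ for infinite $v$. If $v$ is infinite and $\rho(x,y)\leq1$, then also
\begin{equation}\label{eq:lowerarch}
g_v(x,y)\geq\log\rho(x,y)-O(\iota_v(x)).
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be finite and $y\in\Omega_\infty$. Then $g_v(x,y)$ equals $\log|q(x)^{-1}-q(y)^{-1}|_v$ if $x\in\Omega_\infty$, and $-\log|q(y)|_v$ otherwise. Symmetry and the maximum principle outside $\Omega_\infty$ give the remaining cases.

Let $v$ be infinite. Let $\nu$ be the probability measure with density $2/N$, for the hyperbolic area, on the band $1/N<\Im\tau<2/N$ of $\Omega_\infty$. Put $\phi(x)=\int g_v(x,\cdot)\,d\nu$. Jensen's formula gives $0\leq\phi\leq\beta_v+4\pi/N$. Consider
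\[
G(x,y)=\phi(x)+\phi(y)-\int\phi\,d\nu-g_v(x,y).
\]
As a function of $y$ it is square integrable, has $\nu$-mean zero, and its image under the positive Laplacian is $2\pi(\delta_x-\nu)$. If $P_s$ is the heat semigroup of $Y$ and $K_s$ its kernel, it follows that
\[
G(x,y)=2\pi\int_0^\infty\big(P_s(\delta_x-\nu),\,\delta_y-\nu\big)\,ds .
\]
The integrand lies between $-4/N$ and $K_s(x,y)+2/N$. We have $K_1(x,x)\ll\iota_v(x)$. By Selberg's bound $3/16$ for the spectral gap, the integrand is therefore $O\big(e^{-3s/16}\sqrt{\iota_v(x)\iota_v(y)}\big)$ for $s\geq1$.

On the boundary of $\Omega_\infty$ we have $\iota_v\leq N$. Cutting the integral at $s=20\log N$ gives $g_v(x,y)\leq O((\log N)/N)$ for $x,y$ on this boundary. The function $g_v(x,y)-\beta_v(x)-\beta_v(y)$ is subharmonic in each variable away from the boundary, so the upper bound follows.

For (\ref{eq:lowerarch}), cut at $s=1$. The heat kernel $k_s(r)$ of $\BH$ satisfies $2\pi\int_0^1k_s(r)\,ds\leq\log^+(1/r)+O(e^{-r^2/5})$. Fix a lift of $x$ and sum over the lifts of $y$. There are $O(\iota_v(x)e^r)$ of them within distance $r$. Among those within distance $1$, the $n$-th after the nearest is at distance $\gg n/\iota_v(x)$. Hence $G(x,y)\leq-\log\rho(x,y)+O(\iota_v(x))$.
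\end{proof}

Summing over $v$, we get a form of Mumford's inequality: for distinct $x,y\in Y(\Qb)$,
\begin{equation}\label{eq:mumford}
\langle x,y\rangle\leq O\big((h(x)+h(y))/N\big).
\end{equation}
Next put $\gamma_v(x)=\sum_{c\neq\infty}\max(0,-g_v(x,c))$. There are at most $N^{1/2+o(1)}$ cusps, and $\sum_vg_v(x,c)=0$ for each $c\neq\infty$. So Lemma \ref{lem:green} and (\ref{eq:beta}) give the first of the bounds
\begin{equation}\label{eq:cusps}
\sum_v\gamma_v(x)\ll N^{-1/3}h(x),\qquad \iota_v(x)\ll1+\beta_v(x)+\gamma_v(x).
\end{equation}
The second is the Schwarz lemma for $g_v(c,\cdot)$, $c\neq\infty$, which is at most $O(1)$ on $|q_c|<e^{-2\pi}$.

We also need coordinates on $Y$. There are six isomorphisms $X_0(4)\to\BP^1$ that send the cusps to $\{0,1,\infty\}$. A \emph{chart} is a pair $(\lambda_1,\lambda_2)$ of them. It gives two finite \'etale maps
\[
\lambda=\lambda_1(\tau),\quad\lambda'=\lambda_2(N\tau/4)\;:\;Y\longrightarrow\BP^1\setminus\{0,1,\infty\}.
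\]
Let $\vartheta=\lambda\,d/d\lambda$ and define $\xi=(u,u',a,b):Y\to\BA^4$ by
\[
u=\frac{\lambda}{1-\lambda},\qquad u'=\frac{\lambda'}{1-\lambda'},\qquad a=\frac{\vartheta\lambda'}{\lambda'},\qquad b=\frac{\vartheta a}{a}.
\]
The Schwarzian derivative of $\tau$ with respect to $\log\lambda$ is $u(1+u)/2$, and likewise for $\lambda'$. The chain rule gives
\begin{equation}\label{eq:ode}
\begin{gathered}
\vartheta u=u(1+u),\qquad\vartheta u'=au'(1+u'),\qquad\vartheta a=ab,\\
2\,\vartheta b=b^2+u(1+u)-a^2u'(1+u').
\end{gathered}
\end{equation}
This system depends neither on the chart nor on $N$.

\begin{lemma}\label{lem:discs}
Let $x\in Y(\Qb)$ and $E=N^{-1/3}h(x)+(\log N)^2$. For each place $v$ one can choose a chart, numbers $0<r_v\leq1\leq B_v$, and a neighbourhood $U_v$ of $x$ that $t=\lambda/\lambda(x)-1$ maps isomorphically onto the disc $|t|_v<r_v$, with the following properties.
\begin{enumerate}
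\item The coordinates of $\xi$ are bounded by $B_v$ on $U_v$, and $\sum_v\log B_v\ll E$.
\item In any fixed chart, $h(\xi(x))\ll h(x)+(\log N)^2$.
\item Put $m_v(y)=\log(r_v/|t(y)|_v)$ for $y\in U_v$, and $m_v(y)=0$ otherwise. Then for $y\in Y(\Qb)$ different from $x$,
\[
\langle x,y\rangle\geq-\sum_vm_v(y)-O(E).
\]
\item We have $\langle x,x\rangle\geq h(x)/6-O(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the chart that minimizes $|\lambda(x)|_v$ and $|\lambda'(x)|_v$. Then $|\lambda(x)|_v\leq1$ and $|1-\lambda(x)|_v\geq1/2$, with $|1-\lambda(x)|_v=1$ for finite $v$. The same holds for $\lambda'$.

Let $v$ be finite. The disc $|t|_v<1$ of the $\lambda$-line contains no cusp. If $v\nmid N$, the cover $\lambda$ splits over this disc, because it is finite \'etale over $\BZ[1/N]$ and Kummer of degrees dividing $N$ on the Tate discs. We take $r_v=1$. If $v\mid N$, we use the theorem of Dwork and Robba \cite[Theorem 3.1]{DR}: a finite \'etale cover of degree $m$ of the open $p$-adic unit disc splits over the open disc of radius $p^{-1/(p-1)}/m$. We take $r_v=N^{-2}$. In both cases $\lambda,1-\lambda,\lambda',1-\lambda'$ and $a$ have no zero on $U_v$. So they have constant absolute value there, and logarithmic derivatives bounded by $1/r_v$. We take $B_v=1/r_v$.

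Let $v$ be infinite and put $L_v=2-\log|\lambda(x)\lambda'(x)|_v$. Both $\lambda$ and $\lambda'$ are local isometries for the hyperbolic metrics. On $\{|\lambda|\leq2,\ |1-\lambda|\geq1/4\}$ this metric is comparable to $|d\log\lambda|/(2+|\log|\lambda||)$. Take $r_v=c_0/L_v$ with $c_0>0$ small. On the lift of $|t|<2r_v$ we then have $|\lambda'/\lambda'(x)-1|\leq1/4$ and $L_v^{-1}\ll|a|\ll L_v$. By Cauchy's inequality we may take $B_v\ll L_v^3$. By concavity, $\sum_{v\mid\infty}\log L_v\ll\log h(x)\ll E$.

This proves (1) and shows that $\sum_v\log(1/r_v)\ll E$. The coordinates in one chart are fixed integral polynomials in $a$, $b$, $\lambda^{\pm1}$, $(1-\lambda)^{\pm1}$, $\lambda'^{\pm1}$, $(1-\lambda')^{\pm1}$ for any other chart. So (2) follows from (1) and (\ref{eq:paz}).

Let $\ell_v$ be the infimum of $g_v(x,\cdot)-\log|t|_v$ on $U_v$. For finite $v$ this function is constant. We claim that
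\begin{equation}\label{eq:ell}
\sum_v\ell_v\geq-O(E).
\end{equation}
There are three kinds of places.

If $v$ is infinite, then $|t(y)|/L_v\ll\rho(x,y)\leq1$ on $U_v$. By (\ref{eq:lowerarch}), $\ell_v\geq-\log L_v-O(\iota_v(x))$.

If $v$ is finite and $x\in\Omega_c$, then $|d\log\lambda/d\log q_c|_v\leq1$ at $x$, because $\lambda$ is a unit times a power of $q_c$ on $\Omega_c$. For $c\neq\infty$ we have $g_v(x,y)=g_v(x,c)+\log|q_c(y)/q_c(x)-1|_v$ on $\Omega_c$, so $\ell_v\geq-\gamma_v(x)$. For $c=\infty$, the formula in the proof of Lemma \ref{lem:green} gives $\ell_v\geq0$.

Finally let $v$ be finite with $|j(x)|_v\leq1$, and let $y$ be close to $x$. We use the Hauptmodul $f=\eta(\tau)^8/\eta(4\tau)^8=q^{-1}+\cdots$ of $X_0(4)$, for which
\[
j=\frac{(f^2+256f+4096)^3}{f^4(f+16)}.
\]
Its pole at a cusp $c$ of $X$ has order at most the width $e_c$. Apply (\ref{eq:factor}) to $f-f(x)$. All the values of $g_v$ that occur are at most $0$, by Lemma \ref{lem:green}. Hence
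\[
\log|f(y)-f(x)|_v\leq g_v(x,y)-\sum_{c\neq\infty}e_c\,g_v(c,y).
\]
The function $F=\prod_{k\mid N}\big(\Delta(\tau)/\Delta(k\tau)\big)^{k\mu(N/k)}$ has order $\varphi(N)e_c$ at each cusp $c\neq\infty$ and no zero or pole on $Y$. So the last sum equals $\varphi(N)^{-1}\log|F(y)|_v$. Each $\Delta(\tau)/\Delta(k\tau)$ divides $k^{12}$ in the integral closure of $\BZ[j]$ \cite[Chapter 12, \S2]{Lang}, whence $\log|F(y)|_v\geq12\psi(N)\log|N|_v$. Moreover $df/d\log\lambda$ is, up to sign, one of $f$, $f+16$ and $f(f+16)/16$, and both $f$ and $f+16$ divide $2^{36}$ in the same ring. Since $4\mid N$ and $\psi(N)/\varphi(N)\ll\log N$, we get $\ell_v\geq-O(\log N)\log|1/N|_v$.

With (\ref{eq:beta}) and (\ref{eq:cusps}), this proves (\ref{eq:ell}). The minimum principle outside $U_v$ gives $g_v(x,y)\geq\ell_v+\log r_v-m_v(y)$ for all $y\neq x$, and (3) follows.

For (4), use $z=\lambda_0-\lambda_0(x)$ in (\ref{eq:neron}), where $\lambda_0$ is the function $\lambda$ of a fixed chart. The metric $\max(1,|\lambda|,|1-\lambda|)\,|d\lambda|/|\lambda(1-\lambda)|$ is the same in all charts. At $x$ it equals $|dt|_v$ for finite $v$, and is comparable to it for infinite $v$. By the product formula,
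\[
\sum_v\log|(dt/dz)(x)|_v=h(\lambda_0(x))+O(1)=h(j(x))/6+O(1).
\]
Adding (\ref{eq:ell}) gives (4).
\end{proof}

\section{Proof of Theorem \ref{Main3}}

Our main task is to bound the sum $\sum_vm_v(y)$ in Lemma \ref{lem:discs}. View (\ref{eq:ode}) as a vector field $\vartheta$ on $\BA^4$, with formal flow
\[
\Psi_t(\xi)=\sum_{i\geq0}t^i\binom{\vartheta}{i}\xi .
\]
The coefficient of $t^i$ has degree at most $3i+1$ and height $O(i\log(i+1))$. On $U_v$, the Taylor series of $\xi$ is $\Psi_t(\xi(x))$.

We work in $\BA^9$, with coordinates $(\xi,\zeta,t)\in\BA^4\times\BA^4\times\BA^1$. Let $\fd_T$ be the ideal of polynomials $Q$ such that $Q(\xi,\Psi_t(\xi),t)$ is divisible by $t^T$. It is generated by $t^T$ and the four components of $\zeta-\Psi_t(\xi)$, truncated modulo $t^T$. On $\BA^4$ we write $\lambda=u/(1+u)$, $\lambda'=u'/(1+u')$ and $\varpi=u(1+u)u'(1+u')a$. The hypersurface $\varpi=0$ is invariant under the flow. Let $H\subset\BA^9$ be the irreducible hypersurface $\lambda(\zeta)=(1+t)\lambda(\xi)$.

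We call an irreducible subvariety $Z\subset H$ \emph{admissible} if:
\begin{itemize}
\item $t\,\varpi(\xi)\varpi(\zeta)$ does not vanish identically on $Z$;
\item $\lambda(\xi)$ and $\lambda'(\xi)$ are non-constant on $Z$;
\item the Legendre curves with these two parameters are not generically isogenous on $Z$.
\end{itemize}

\begin{lemma}\label{lem:mult}
Let $Z$ be admissible of degree at most $D$. Along every prime divisor of the normalization of $Z$ on which $t$ vanishes, some component of $\zeta-\Psi_t(\xi)$ has order $O(D^2)$.
\end{lemma}

\begin{proof}
Cut $Z$ with $\dim Z-1$ very general complex hyperplanes. This gives an admissible curve with a branch through a general point of the divisor, and the order along the branch is at least the order along the divisor. So we may assume that $Z$ is a curve. Let $B$ be its smooth complete model, of genus at most $D^2$. Let $o\in B$ be the given point, $z$ a local parameter at $o$, and suppose that $\zeta-\Psi_t(\xi)=O(|z|^e)$. The series converges near $o$, since $t(o)=0$. Let $\Sigma\subset B$ consist of $o$, the poles of the coordinates and the zeros of $\varpi(\xi)\varpi(\zeta)$. Then $\#\Sigma\ll D$.

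We first construct a first integral of (\ref{eq:ode}). A point of $\BC^4$ with $\varpi\neq0$ is the $2$-jet of a map $\lambda\mapsto\lambda'$. Through local inverses $\tau,\tau'$ of Legendre's function, it is the $2$-jet of a map $\tau\mapsto\tau'$. Let $M\in\mathrm{PGL}_2(\BC)$ be the M\"obius map with this $2$-jet, viewed in $\mathrm{GL}_3(\BC)$ by the adjoint representation. The system (\ref{eq:ode}) says that the Schwarzian derivative of $\tau'$ with respect to $\tau$ vanishes, so $M$ is constant along trajectories. The monodromy of $M$ is $M\mapsto\gamma'M\gamma^{-1}$ with $\gamma,\gamma'\in\Gamma(2)$. Its entries are polynomials in the coordinates, $1/\varpi$, the Legendre periods and their derivatives.

In particular, the branches of $M(\xi)$ and $M(\zeta)$ are holomorphic on $B\setminus\Sigma$, and grow at most like a pole of order $O(D)$ in sectors at the points of $\Sigma$. We may assume that $e/D$ is large. Near $o$, continue $M$ from $\xi$ along the trajectory to $\Psi_t(\xi)$, and then along the segment to $\zeta$. On this segment $|\varpi|\geq|z|^{O(D)}$, and the derivatives of $M$ are at most $|z|^{-O(D)}$. For these branches we get, in a sector at $o$,
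\[
M(\zeta)-M(\xi)=O\big(|z|^{e-O(D)}\big).
\]

We claim that this difference is not identically zero. Suppose that it is. Let $\tau_1,\tau_2$ be the values of $\tau,\tau'$ at $\xi$, and $\tau_3,\tau_4$ their values at $\zeta$. Every element $(\gamma_i)$ of their joint monodromy group satisfies
\begin{equation}\label{eq:mono}
\gamma_2M_0\gamma_1^{-1}=\gamma_4M_0\gamma_3^{-1},
\end{equation}
where $M_0$ is the value of $M(\xi)$ at a base point. Let $\mathfrak g\subset\mathfrak{sl}_2^4$ be the Lie algebra of the Zariski closure of this group. It is semisimple. It surjects onto the $i$-th factor if $\tau_i$ is non-constant, and maps to zero otherwise. It surjects onto a pair of non-constant factors unless $\tau_k=\gamma\tau_i$ with $\gamma\in\mathrm{GL}_2^+(\BQ)$, in which case its image is the graph of $\Ad\gamma$. (This follows from Goursat's lemma and the theorem of the fixed part; see \cite{And2}.)

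Since $Z$ is admissible, $\mathfrak g$ has a simple ideal $\{(W,0,A_3W,A_4W):W\in\mathfrak{sl}_2\}$, where each $A_i$ is zero or an automorphism of $\mathfrak{sl}_2$. Differentiating (\ref{eq:mono}) gives $A_4=\Ad(M_0)(A_3-1)$. An automorphism of $\mathfrak{sl}_2$ has determinant $1$ and has $1$ as an eigenvalue. The first property excludes $A_3=0$. The second then makes $A_4$ singular, so $A_4=0$ and $A_3=1$. Hence $\tau_3=\tau_1$, and $t=0$ on $Z$. This contradiction proves the claim.

Take a non-zero entry of $M(\zeta)-M(\xi)$. Its branches span a space of dimension $r\leq18$. The Wronskian of a basis is a non-zero $\binom r2$-fold differential on $B\setminus\Sigma$ of moderate growth, which monodromy multiplies by constants. By the residue theorem its local exponents add up to $\binom r2(2\,\mathrm{genus}(B)-2)$. Their real parts are non-negative outside $\Sigma$, at least $-O(D)$ on $\Sigma$, and at least $e-O(D)$ at $o$. Therefore $e\ll D^2$.
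\end{proof}

The height of a subvariety of $\BA^9$ will mean that of its projective closure \cite{BGS}. We use two standard facts, in which the number of variables is fixed and $D\geq2$.
\begin{itemize}
\item If $Z$ and a polynomial $P$ have degree and height at most $D$, then the components of $Z\cap\{P=0\}$ have degree and height $D^{O(1)}$. This is the arithmetic B\'ezout theorem \cite{BGS}.
\item For ideals generated in degree at most $D$, the radicals, ideal quotients and Gr\"obner bases have generators of degree $D^{O(1)}$. An element of degree at most $D$ of such an ideal is a combination of the generators with coefficients of degree $D^{O(1)}$ \cite{Sei,Dub,Lap}.
\end{itemize}
In particular, if $Z$ has degree and height at most $D$, then its ideal $I(Z)$ is generated in degree $D^{O(1)}$. Moreover $Z$ has a Zariski dense set of points of height $D^{O(1)}$, obtained by setting $\dim Z$ algebraically independent coordinates equal to roots of unity.

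\begin{lemma}\label{lem:aux}
Let $D\geq2$ be an integer. Let $Z$ be admissible, defined over $\Qb$, of degree and height at most $D$. There are an integer $1\leq k\leq D^{O(1)}$ and polynomials $P,Q$ over $\Qb$, of degree and affine height $D^{O(1)}$, such that
\[
\deg P\leq k,\qquad P\notin I(Z),\qquad P-Q\in I(Z),\qquad Q\in\fd_{Dk}.
\]
\end{lemma}

\begin{proof}
Put $m=\dim Z$. Let $\mu_0\geq1$ be an integer bounding the orders in Lemma \ref{lem:mult}, and put $\mu=\mu_0D$. Let $\Gamma$ be a component of $Z\cap\{t=0\}$, and $\mathcal O$ the local ring of $Z$ at $\Gamma$. A general linear combination $F\in\fd_{\mu+1}$ of the truncated components of $\zeta-\Psi_t(\xi)$ has order at most $\mu_0$ along each divisor of the normalization above $\Gamma$. Hence
\[
\mathrm{length}(\mathcal O/F)\leq\mu_0\,\mathrm{length}(\mathcal O/t)\leq\mu ,
\]
and $t^\mu\in F\mathcal O$. The ideal $\mathfrak c=\big((I(Z)+\fd_{\mu+1}):t^\mu\big)$ thus contains $I(Z)$ and $t$, but vanishes on no such $\Gamma$. Its zero set has dimension at most $m-2$, and is empty if $m=1$.

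Take a Gr\"obner basis of $\mathfrak c$, of degree $D^{O(1)}$, for an order that refines the degree. Call a monomial \emph{standard} if it is not in the initial ideal. At most $m-2$ exponents of a standard monomial exceed the degree of the basis. So there are at most $D^{O(1)}l^{m-2}$ standard monomials of degree at most $l$, for $l\geq1$.

For $f$ in the basis, express $t^\mu f$ in terms of the generators of $I(Z)+\fd_{\mu+1}$. Let $T>\mu$. Modulo $\fd_T$, each truncated component of $\zeta-\Psi_t(\xi)$ in this expression equals the sum of the terms of $\Psi_t(\xi)$ of order greater than $\mu$. We obtain
\begin{equation}\label{eq:rewrite}
t^\mu f\equiv\sum_{i\geq1}t^{\mu+i}f_i\pmod{I(Z)+\fd_T},\qquad\deg f_i\leq D_1i,
\end{equation}
where $D_1=D^{O(1)}$ does not depend on $T$.

Let $P_0$ have degree at most $l$. Divide it by the Gr\"obner basis and apply (\ref{eq:rewrite}) to $t^\mu P_0$. Do the same with the coefficient of $t^{\mu+1}$, and so on. This shows that $t^\mu P_0\equiv\sum_{i<T}t^{\mu+i}s_i$, where $s_i$ is a combination of standard monomials of degree at most $l+D_1i$.

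Take $T=2Dl$ with $l\geq\mu$. The classes of the polynomials $t^\mu P_0$ modulo $I(Z)+\fd_T$ then span a space of dimension at most $D^{O(1)}l^{m-1}$. Their classes modulo $I(Z)$ span a space of dimension at least $l^m/m!$. So for some $l=D^{O(1)}$ there is $P=t^\mu P_0$ that lies in $I(Z)+\fd_T$ but not in $I(Z)$. We put $k=2l$, and can choose $Q$ of degree $D^{O(1)}$.

It remains to control the heights. Within these degree bounds, the conditions $P-Q\in I(Z)$ and $Q\in\fd_T$ amount to $D^{O(1)}$ linear equations of height $D^{O(1)}$ in the coefficients. For the first condition, evaluate at points of $Z$ of height $D^{O(1)}$. By Cramer's rule the space of solutions has a basis of height $D^{O(1)}$, and one member of this basis has $P\notin I(Z)$.
\end{proof}

We can now prove the inequality opposite to (\ref{eq:mumford}).

\begin{prop}\label{prop:reverse}
There is an absolute constant $0<c\leq1/20$ such that the following holds for large $N$. If $x\in Y(\Qb)$ is non-CM with $h(x)\geq N^{1/3}$, and $y\in Y(\Qb)$ is different from $x$, then
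\[
\langle x,y\rangle\geq-N^{-c}\big(h(x)+h(y)\big).
\]
\end{prop}

\begin{proof}
Here $E\ll N^{-1/4}h(x)$ in Lemma \ref{lem:discs}. Fix one of the $36$ charts. Let $\mathcal V$ be the set of places at which this chart was chosen and $y\in U_v$. By Lemma \ref{lem:discs}(3), it suffices to show that
\begin{equation}\label{eq:goal}
\sum_{v\in\mathcal V}m_v(y)\ll N^{-2c}\big(h(x)+h(y)\big).
\end{equation}
We may assume that $\mathcal V$ is not empty, so that $t(y)\neq0$. The point $\mathbf p=(\xi(x),\xi(y),t(y))$ lies on $H$, and $h(\mathbf p)\ll h(x)+h(y)$ by Lemma \ref{lem:discs}(2).

We construct a decreasing sequence of irreducible varieties $Z$ through $\mathbf p$, each with a bound $D$ on its degree and height. We start from $Z=H$ and $D=\lceil N^{2c}\rceil$. There will be at most eight steps, each replacing $D$ by $D^{O(1)}$. We choose $c$ so small that every quantity $D^{O(1)}$ that occurs is at most $N^{1/10}$.

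Each such $Z$ is admissible. Indeed $t\,\varpi(\xi)\varpi(\zeta)\neq0$ at $\mathbf p$. If $\lambda(\xi)$ or $\lambda'(\xi)$ were constant on $Z$, its value would have height $D^{O(1)}$, contradicting $h(x)\geq N^{1/3}$ and (\ref{eq:paz}). If the two Legendre curves were generically isogenous, the cyclic isogeny between them would have degree $N/4$, because $x$ is non-CM. The image of $Z$ under the two $j$-invariants would then be dense in the curve $\Phi_{N/4}=0$. But this image has degree $O(D)$.

Take $k,P,Q$ from Lemma \ref{lem:aux}. If $P(\mathbf p)=0$, replace $Z$ by a component of $Z\cap\{P=0\}$ through $\mathbf p$. The dimension drops, and a point is not admissible. So we reach a stage at which $P(\mathbf p)\neq0$.

Let $\|\cdot\|_v$ be the largest absolute value of the coefficients for finite $v$, and the sum of their absolute values for infinite $v$. For $v\in\mathcal V$, the function $z\mapsto Q(\xi(x),\xi(z),t(z))$ on $U_v$ vanishes at $x$ to order at least $Dk$, and equals $P(\mathbf p)$ at $y$. By the Schwarz lemma,
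\[
\log|P(\mathbf p)|_v\leq\log\|Q\|_v+\deg Q\,\log B_v-Dk\,m_v(y).
\]
At the other places we use $\log|P(\mathbf p)|_v\leq\log\|P\|_v+k\max_i\log^+|\mathbf p_i|_v$. The product formula gives
\[
Dk\sum_{v\in\mathcal V}m_v(y)\leq k\,h(\mathbf p)+O(N^{1/10}E).
\]
Since $D\geq N^{2c}$, this implies (\ref{eq:goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Assume first that $4\mid N$. Let $x\in Y(\Qb)$ be non-CM of degree $d\leq N^{c/3}$, and let $\CD$ be the sum of its conjugates. We show that $x$ occurs in $wZ_n\CD$ for some $n\leq8d$. Suppose that it does not.

By (\ref{eq:GR}) we have $h(x)\geq N^{1/3}$. Hence $\langle x,x\rangle\geq h(x)/7$ by Lemma \ref{lem:discs}(4). By (\ref{eq:paz}), the points $y$ of $Z_n\CD$ and $wZ_n\CD$ satisfy $h(y)\ll h(x)+\log n$. We apply (\ref{eq:winding}) with $T=N^{c/2}$, noting that $\deg Z_n\leq n^{1+o(1)}$.

On the left, $x$ itself occurs for $n=1$, and any other occurrence of $x$ contributes positively. Proposition \ref{prop:reverse} applies to all other points. So the left side is at least
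\[
\tfrac12\langle x,x\rangle-d\,T\,N^{-c+o(1)}h(x).
\]

On the right, (\ref{eq:mumford}) shows that the points different from $x$ contribute at most $d\,T^{-1}N^{o(1)}h(x)$. Now fix a conjugate $x'$ of $x$. A rational matrix sending one given non-CM point of $\BH$ to another is unique up to scalars. So if $x$ occurs in some $wZ_nx'$, it does so with multiplicity one, and exactly for $n=n_0m^2$, $m\geq1$. By assumption $n_0>8d$. The occurrences of $x$ therefore contribute at most
\[
d\cdot\frac{\pi^2/6}{8d}\,\langle x,x\rangle\leq\tfrac14\langle x,x\rangle .
\]

Comparing the two sides gives $\langle x,x\rangle\leq dN^{-c/2+o(1)}h(x)$, which is false for large $N$.

Thus $wx$ occurs in $Z_nx^\sigma$ for some $\sigma$ and some $n\leq8d$. If $\gamma\in R_n$, then $\gamma$ and $w\gamma w^{-1}$ are both integral of determinant $n$. So there are isogenies of degree $n$ from $j(x)^\sigma$ to $j_N(x)$, and from $j_N(x)^\sigma$ to $j(x)$.

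For general $N$, take $\delta=c/4$. Since $\alpha$ is non-CM, the pair $(\alpha,\alpha')$ comes from a unique point of $Y_0(N)$, which has degree $d$. Lift it to a point of $Y_0(4N)$, of degree at most $6d$, and apply what we have just shown. As $j(4N\tau)$ is $4$-isogenous to $j(N\tau)$, we obtain the required isogenies, of degrees at most $4\cdot8\cdot6d\leq200d$.
\end{proof}

\section{Proof of Theorems \ref{Main1} and \ref{Main2}}

Fix a finitely generated field $K\subset\BC$, with algebraic closure $\overline K\subset\BC$. Implied constants may now depend on $K$ and on the varieties under consideration. We first show that a square factor in the level rules out the symmetry in Theorem \ref{Main3}.

\begin{lemma}\label{lem:square}
Let $\alpha,\alpha'\in\overline K$ be non-CM with $\Phi_N(\alpha,\alpha')=0$, and let $m^2\mid N$. Then $[K(\alpha,\alpha'):K]\gg m^\delta$.
\end{lemma}

\begin{proof}
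If $\alpha$ is transcendental, we use gonality as in \cite{Pil2}. The field $\Qb K(\alpha,\alpha')$ is the function field of a variety that dominates $X_0(N)$ and has a dominant map of degree $\ll[K(\alpha,\alpha'):K]$ to a projective space. Restricting to a general line, we see that this degree is at least the gonality of $X_0(N)$, which is $\gg N$ by \cite{Abr}.

If $\alpha$ is algebraic, it suffices to bound $d=[\BQ(\alpha,\alpha'):\BQ]$. We use the trees of Elkies \cite{Elk}. The isogeny class of $\alpha$ is the restricted product of the vertex sets of the Bruhat--Tits trees of the groups $\mathrm{PGL}_2(\BQ_p)$. The cyclic isogeny between two members has degree $\prod p^{d_p}$, where $d_p$ is their distance in the $p$-th tree. The group of $\sigma\in\Gal(\Qb/\BQ)$ preserving the class acts on each tree by isometries, with finite orbits. So it fixes a point $o_p$, which is a vertex or the midpoint of an edge.

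The segment from $\alpha$ to $\alpha'$ in the $p$-th tree has length at least $2\,\mathrm{ord}_p(m)$. It therefore contains a path between vertices, of length $\mathrm{ord}_p(m)$, that leads directly away from $o_p$. The initial and final vertices of these paths define $\beta$ and $\beta'$ with $\Phi_m(\beta,\beta')=0$. They lie in $\BQ(\alpha,\alpha')$, since an isometry fixing the ends of a segment fixes all of it.

If $\beta^\sigma$ is isogenous to $\beta'$, then $\beta^\sigma$ is as far from each $o_p$ as $\beta$ is. Its distance to $\beta'$ is thus at least $\mathrm{ord}_p(m)$, and the isogeny has degree at least $m$. Theorem \ref{Main3} applied to $(\beta,\beta')$ gives $m<N_0$, or $d>m^\delta$, or $m\leq200d$.
\end{proof}

The rest of the argument is the counting method of Habegger and Pila. We give it in a form that applies to a restricted family of special subvarieties. The \emph{complexity} $\cx(S)$ of a special subvariety is the maximum of $1$, its levels, and the absolute discriminants of its constant coordinates. For $I\subset\{1,\dots,n\}$, let $\pi_I$ be the projection to $Y(1)^I$. We say that $S$ is \emph{minimal for} $V$ if
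\[
\codim S>\dim V,\qquad\codim\pi_I(S)\leq\dim\pi_I(V)\quad\text{for every proper subset }I.
\]

\begin{lemma}\label{lem:count}
Let $V\subset Y(1)^n$ be Hodge generic and defined over $K$, and let $\kappa>0$. Consider the points $P\in V(\overline K)$ that lie on a special subvariety $S$, minimal for $V$, with $[K(P):K]\geq\kappa\cx(S)^\kappa$. These points are not Zariski dense in $V$.
\end{lemma}

\begin{proof}
For an irreducible $A\subset V$, let $\langle A\rangle$ be the smallest weakly special subvariety containing it, that is, we allow arbitrary constant coordinates. Put $\dfc(A)=\dim\langle A\rangle-\dim A$. One calls $A$ \emph{geodesic-optimal} if $\dfc(A')>\dfc(A)$ for every irreducible $A'$ with $A\subsetneq A'\subset V$. By \cite[Proposition 6.6]{HP2} and \cite{PT}, only finitely many equations $\Phi_N(x_i,x_k)=0$, $i\neq k$, hold between non-constant coordinates of geodesic-optimal subvarieties.

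Let $V'$ consist of the points of $V$ that satisfy one of these equations, and of those at which a fibre of some $\pi_I|_V$ has local dimension greater than $\dim V-\dim\pi_I(V)$. This is a proper closed subset, defined over $K$. There are finitely many $S$ of bounded complexity, so it suffices to show that $P\in V'$ when $\cx(S)$ is large.

We may fix the set of constant coordinates of $S$, and the partition of the others into classes of related coordinates. Choose a representative in each class. Let $\mathcal F$ be the standard fundamental domain. Consider the pairs $(g,z)$ with $z\in\mathcal F^n$ and $j(z)\in V$, such that $z_k=g_k\in\BH$ for each constant coordinate $k$, and $z_k=g_kz_i$ with $g_k\in\mathrm{GL}_2^+(\mathbb R)$ for each $k$ in the class represented by $i$. They form a set definable in $\mathbb R_{\mathrm{an},\exp}$. Each conjugate of $P$ over $K$ gives such a pair, in which the real coordinates of $g$ have degree at most $2$ and multiplicative height $\ll\cx(S)^{O(1)}$ (see \cite[Lemma 5.2]{HP1}).

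There are at least $\kappa\cx(S)^\kappa$ different values of $z$ among these pairs. For large $\cx(S)$, the counting theorem \cite[Corollary 7.2]{HP2} gives a continuous path $(g(s),z(s))$, $0\leq s\leq1$, in this set. The path is analytic on $(0,1)$, its part $g$ is semialgebraic, its part $z$ is non-constant, and $j(z(0))$ is a conjugate of $P$. The Zariski closure $A$ of the image of $j\circ z$ is irreducible of positive dimension. The Ax--Schanuel theorem \cite{PT} gives
\[
\dfc(A)\leq\trdeg_{\BC}\BC(z)-1 .
\]

Choose a geodesic-optimal $A'\supset A$ with $\dfc(A')\leq\dfc(A)$. If two non-constant coordinates of $A'$ are related, then $A'\subset V'$. Otherwise $\langle A'\rangle$ is a fibre of $\pi_I$ for a proper subset $I$, and $z_i$ is constant for $i\in I$. The field $\BC(g)$ has transcendence degree at most $1$. Over it, $z$ is determined by one coordinate in each class that does not meet $I$. Hence
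\[
n-\#I-\dim A'=\dfc(A')\leq\dim S-\dim\pi_I(S).
\]
It follows that
\[
\dim A'\geq\codim S-\codim\pi_I(S)>\dim V-\dim\pi_I(V),
\]
and again $A'\subset V'$. So a conjugate of $P$ lies in $V'$, and therefore so does $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Choose $K$ so that $V$ is defined over it. The $\overline K$-points of each $V\cap S$ are dense in it, so we only consider these. Let $P$ be one of them. If a class of related coordinates of $S$ takes CM values at $P$, we fix these coordinates at their values. The smaller special subvariety still belongs to $\mathcal S$. So we may assume that the non-constant coordinates of $S$ are non-CM at $P$.

Choose $I$ minimal with $\codim\pi_I(S)>\dim\pi_I(V)$. The closure $V_I$ of $\pi_I(V)$ is Hodge generic. The special subvariety $\pi_I(S)$ is minimal for it, and its levels are levels of $S$. Apply Lemma \ref{lem:square} to these levels, and Siegel's lower bound for class numbers to the constant coordinates. We get
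\[
[K(\pi_I(P)):K]\geq\kappa\cx(\pi_I(S))^\kappa
\]
with $\kappa=\kappa(K,\varepsilon)>0$. By Lemma \ref{lem:count}, $\pi_I(P)$ lies in a proper closed subset of $V_I$ that does not depend on $P$ or $S$. There are finitely many sets $I$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Let $C$ be defined over the number field $K$. Only finitely many points of $C$ satisfy two independent special conditions involving at most three coordinates. This is \cite[Theorem 1.1]{Pap}, applied to projections of $C$, together with the Andr\'e--Oort theorem \cite{Pil1}. After projecting and renumbering, we are left with $n=4$, the pair $\{1,2\}$ not symmetric, and points $P$ with non-CM coordinates on
\[
S:\quad\Phi_N(x_1,x_2)=\Phi_M(x_3,x_4)=0 .
\]
Since $C$ is Hodge generic, neither $(x_1,x_2)$ nor $(x_3,x_4)$ is constant on it. So $S$ is minimal for $C$. Put $d=[K(P):\BQ]$. By Lemma \ref{lem:count}, it suffices to show that $N,M\ll d^{O(1)}$.

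Suppose that $N\geq N_0$ and $d\leq N^\delta$. By Theorem \ref{Main3}, some pair $(P,P^\sigma)$ solves the system (\ref{eq:sym}) for $\{1,2\}$, with $r,s\leq200d$. This system has finitely many solutions, and there are finitely many curves $C^\sigma$. The arithmetic B\'ezout theorem and (\ref{eq:cohen}) give $h(P)\ll d^{O(1)}$, and then (\ref{eq:GR}) gives $N\ll d^{O(1)}$. The last bound is trivial if $N<N_0$ or $d>N^\delta$, so it always holds.

Now $P$ lies in the finite set $C\cap\{\Phi_N(x_1,x_2)=0\}$. Using the arithmetic B\'ezout theorem and (\ref{eq:cohen}) again, we get $h(P)\ll\psi(N)\log2N\ll d^{O(1)}$. Finally (\ref{eq:GR}), applied to $(P_3,P_4)$, gives $M\ll d^{O(1)}$.
\end{proof}

\begin{rem}\label{rem:limit}
If the conclusion of Theorem \ref{Main3} could be replaced by a contradiction, the proof of Theorem \ref{Main1} would give the Zilber--Pink conjecture for $Y(1)^n$ in full. Our method does not achieve this. When $x$ is conjugate to $wx$ we have $w\CD=\CD$, and (\ref{eq:winding}) then follows from (\ref{eq:fricke}) alone. For $d=2$, excluding such points would mean that $X_0^+(N)$ has only cuspidal and CM rational points for large $N$, which is part of the conjecture of Elkies \cite{Elk} on $\BQ$-curves.
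\end{rem}

\end{document}
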